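# Near-transversals in large Latin hypercubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A near-transversal in a Latin hypercube of order $n$ is a set of $n-1$ cells with distinct symbols, no two of which agree in any coordinate. Brualdi and Stein conjectured that every Latin square has one, and Montgomery proved this for large $n$. We prove the corresponding statement in all dimensions: with at most finitely many exceptions, every Latin hypercube has a near-transversal. This is best possible when the order and the dimension are both even, and otherwise it is one cell short of a conjecture of Wanless. The result extends to polystochastic matrices.

The same argument shows that, for fixed $k\ge3$ and large $n$, every Steiner system $S(k-1,k,n)$ has a matching missing at most $k+2$ points.

## 1 Introduction

A *Latin hypercube* of order $n$ and dimension $d\ge2$ is an array indexed by $[n]^d$ and filled with $n$ symbols, each occurring once on every line. Here a *line* is obtained by varying one coordinate and fixing the others. A *partial transversal* is a set of cells with distinct symbols, no two of which agree in any coordinate. It is a *transversal* if it has $n$ cells, and a *near-transversal* if it has $n-1$.

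When $n$ and $d$ are even, a transversal need not exist. To see this, give the cell $(x_1,\dots,x_d)$ the symbol $-(x_1+\dots+x_d)$ modulo $n$. Adding all the coordinates and symbols of a transversal would give $(d+1)n/2\equiv0\pmod n$, which is false.

For $d=2$, Ryser conjectured that a transversal exists whenever $n$ is odd, and Brualdi and Stein conjectured that a near-transversal always exists. Keevash, Pokrovskiy, Sudakov and Yepremyan [8] found partial transversals with $n-O(\log n/\log\log n)$ cells. Montgomery [12] then proved the Brualdi–Stein conjecture for large $n$.

In higher dimensions, Ryser's conjecture has the following extension, due to Wanless [22]. The case $d=3$ was conjectured earlier by Sun [17].

**Conjecture 1.1 (Wanless).** *Every Latin hypercube of odd order or odd dimension has a transversal.*

This is known for $n\le5$, with the last two orders due to Taranenko [19] and to Perezhogin, Potapov and Vladimirov [16]. The counterpart of the Brualdi–Stein conjecture has no parity condition.

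**Problem 1.2.** *Does every Latin hypercube have a near-transversal?*

Taranenko [20] studied near-transversals in the hypercubes obtained by iterating a quasigroup many times. For general hypercubes, Problem 1.2 has to our knowledge been open for large $n$ in every dimension $d\ge3$. The best bound we know of in the literature is $n-\sqrt n$. It follows by restricting to the cells with $x_2=\dots=x_d$ and applying the extension of Woolbright's argument [23] by Barát, Gyárfás and Sárközy [2]. Montgomery's theorem does not apply to this restriction, which is Latin in only one direction.

We answer Problem 1.2 for all but finitely many hypercubes.

**Theorem 1.3.** *There is an $n_0$ such that every Latin hypercube of order $n$ and dimension $d$ with $\max\{n,d\}\ge n_0$ has a near-transversal.*

Our proof allows fractional entries. A function $A:[n]^k\to[0,1]$ is *polystochastic* if every line has sum $1$. A Latin hypercube of dimension $d$ is a $\{0,1\}$-valued example with $k=d+1$, the symbol being the last coordinate. Taranenko [18] extended Conjecture 1.1 to this setting. Theorem 1.3 is a special case of the following result.

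**Theorem 1.4.** *There is an $n_0$ such that, if $k\ge3$ and $\max\{n,k\}\ge n_0$, then every polystochastic $A:[n]^k\to[0,1]$ has $n-1$ positive entries, no two of which agree in any coordinate.*

We also obtain a version of Montgomery's theorem in which each cell comes from a different square.

**Theorem 1.5.** *Let $n$ be sufficiently large. Given any $n-1$ Latin squares of order $n$ on the same symbols, one can choose a cell from each so that the chosen cells have distinct rows, distinct columns and distinct symbols.*

Our last result concerns designs. A *$(k-1)$-$(n,k,\lambda)$ design* is a multiset of $k$-subsets of $[n]$, called blocks, which covers every $(k-1)$-set exactly $\lambda$ times. When $\lambda=1$ it is a Steiner system $S(k-1,k,n)$. Montgomery [12] proved, for large $n$, Brouwer's conjecture that a Steiner triple system has a matching missing at most four points. For $k\ge4$, the general results on hypergraph matchings [1, 9, 21] leave a power of $n$ uncovered.

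**Theorem 1.6.** *For each $k\ge3$, all sufficiently large $n$ and every $\lambda\ge1$, every $(k-1)$-$(n,k,\lambda)$ design has disjoint blocks covering all but at most $k+2$ points.*

We use the central idea of [12]. An absorber cannot take an arbitrary leftover set, because the array may conceal a group. Montgomery therefore uses *switchers* to absorb only sets which behave as if they had sum zero. An *addition structure* converts any leftover into such a set and a bounded remainder. Zero-sum absorption in a known group appears also in [3, 15].

We implement this idea differently, replacing the colour classes of [12] by a norm on the lattice generated by typical edges. (For lattices in matching problems, see [7].) The proof does not use the main theorems of [12].

Section 2 sketches the argument. Section 3 states a technical theorem and reduces it to several components, which are proved in Sections 4–7. Section 8 treats designs, and Section 9 contains final remarks.

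## 2 Exposition

### 2.1 Notation

Except in Section 3.4, the integer $k\ge3$ is fixed and $n$ is sufficiently large. All asymptotic estimates depend only on $k$. Logarithms are natural unless a base is shown. We identify a set of points with its indicator vector, so that sets and edges can be added and subtracted.

### 2.2 Proof sketch

Regard the positive entries of the array as the edges of a $k$-partite hypergraph. Suppose that its points can be labelled in an abelian group so that every edge has sum zero. Then only sets of sum zero can be absorbed. Whatever the group is, a signed sum of edges has sum zero. We therefore aim to absorb the sets which are short signed sums of edges.

The difficulty is that a matching cannot use an edge negatively, or use a point twice. We represent each occurrence of a point $u$ by the other $k-1$ points of a new edge through $u$. An edge is then represented by $k(k-1)$ points, which we call a *rim*. Almost every rim has many switchers, which can either cover it or leave it uncovered. Linking these switchers, we can realise any list of signed edges so that every sublist can be selected.

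Next, we need one short list which serves every possible leftover. Modulo $O(\log n)$ edges, each typical point is an integer combination of a fixed set of $O(\log n)$ points. In so few dimensions, a pigeonhole argument supplies the list.

Finally, we add up the leftover, $k$ points at a time, until only three points remain. These three are omitted and the rest are absorbed.

## 3 Preliminaries

### 3.1 The technical theorem

Let $V_1,\dots,V_k$ be disjoint sets of $n$ *points*, and let $w:V_1\times\dots\times V_k\to[0,1]$ satisfy the following condition.

**A1.** Every line in direction $1$, $2$ or $3$ has sum $1$.

An *edge* is a tuple $e$ with $w(e)>0$. A *random edge* is chosen with probability $w(e)/n^{k-1}$. A *random edge through $u$* is a random edge conditioned to contain $u$. We will repeatedly use the following restatement of A1.

$(\ast)$ For each $h\in\{1,2,3\}$, the coordinates of a random edge other than the $h$th are independent and uniform. Given them, the $h$th coordinate has the distribution given by $w$ on the corresponding line.

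In particular, any two coordinates of a random edge are independent and uniform.

To treat designs at the same time, we give each point a *site*, in one of two ways.

- In the *partite case*, every point is its own site.
- In the *symmetric case*, every $V_i$ is a copy of $[n]$, and the site of a point is the corresponding element of $[n]$.

A collection of points is *simple* if its sites are distinct. A *matching* is a set of edges whose points together form a simple collection. A set of points is *matchable* if it is the union of the edges of a matching. We also assume the following, which is automatic in the partite case.

**A2.** For every point $u$, a random edge through $u$ is simple with probability at least $1-n^{-1/2}$.

Finally, fix a set $B$ of sites to discard. In the partite case, it consists of one point from each of $V_4,\dots,V_k$. In the symmetric case, it satisfies $|B|<k$ and $n-|B|\equiv3\pmod k$.

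**Theorem 3.1.** *If A1 and A2 hold, then there is a matching which avoids $B$ and covers all but three of the other sites.*

We keep this setting until the end of Section 7.

### 3.2 Main component results

The first component provides most of the matching.

**Theorem 3.2 (Almost-perfect matchings).** *Let $S$ contain all but at most $n/\log n$ sites. In the partite case, suppose that it has equally many in each class. Then some matching within $S$ covers all but $O(n^{1-1/(2k)})$ sites of $S$.*

A *frame* consists of an edge $e=(u_1,\dots,u_k)$, its *centre*, and an edge $e_i$ through $u_i$ for each $i$. Its *rim* $X$ consists of the points of the $k$ sets $e_i\setminus\{u_i\}$. In a *random frame*, $e$ is a random edge and, given $e$, the $e_i$ are independent random edges through the $u_i$.

A *switcher* for $X$ is a set $Z$ of at most $\log^2n$ points, disjoint from $X$, such that both $Z$ and $Z\cup X$ are matchable. A frame is *robust* if its $k^2$ points form a simple collection and, for every set $W$ of at most $n/\log^4n$ sites, its rim has a switcher with no site in $W$.

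**Theorem 3.3 (Switchers).** *For some $\delta=o(1)$, we can designate certain points and edges as* good *so that the following hold.*

**B1.** *All but at most $\delta n$ points are good, and good edges contain only good points.*

**B2.** *A random edge is good with probability at least $1-\delta$. The same holds for a random edge through any good point.*

**B3.** *A random frame with any given good centre is robust with probability at least $1-\delta$.*

Fix such a choice. For an integer vector $x$ indexed by the points, let $\|x\|$ be the least $m$ for which
$$x=\pm f_1\pm\dots\pm f_m$$
with all $f_i$ good edges. Repetition is allowed, and $\|x\|=\infty$ if there is no such expression. Clearly $\|x+y\|\le\|x\|+\|y\|$. A *list* is a multiset of signed good edges.

**Theorem 3.4 (Absorption structure).** *Let $U$ be a simple set of good points and $\mathcal F$ a list, with $|U|+|\mathcal F|\le n/\log^7n$. There is a set $A$ of $O((|U|+|\mathcal F|)\log^2n)$ points, avoiding $B$ and the sites of $U$, with the following property. Whenever $L\subseteq U$ is the sum of a sublist of $\mathcal F$, the set $A\cup L$ is matchable.*

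**Theorem 3.5 (Addition structure).** *For every set $U$ of good points, there is a list $\mathcal F$ of length $O(|U|\log^3n)$ such that every $L\subseteq U$ with $\|L\|\le10|U|$ is the sum of a sublist of $\mathcal F$.*

A *good triple* is an element of $V_1\times V_2\times V_3$ whose points are good.

**Lemma 3.6 (Remainders).** *Let $p$ be a good triple, and let $t$ consist of one good point from each class. There are at least $n/40$ good triples $p'$, together forming a simple collection, such that $\|p+t-p'\|\le2k+7$.*

### 3.3 Proof of the technical theorem from the component results

*Proof of Theorem 3.1.* We first reserve a small random set for covering the leftover, as in [14].

For each point $u$, there are $\Omega(n)$ simple edges through $u$ whose other points are good, avoid $B$, and together form a simple collection. Indeed, suppose that fewer than $n/(4k^2)$ have been chosen. By A2, B1 and $(\ast)$, a random edge through $u$ is unsuitable with probability at most $1/4+o(1)$.

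Also, for each good triple $p$, Lemma 3.6 with $t$ a good edge gives $\Omega(n)$ good triples $p'$ with $\|p-p'\|\le2k+8$. We may take these to avoid $B$ and to form a simple collection.

Let $q=n^{-1/(4k^2)}$. Select each site outside $B$ independently with probability $q$. At each selected site choose a uniformly random point, and put it in $U$ if it is good. By Chernoff's bound and a union bound, there is an outcome with $|U|=\Theta(qn)$ and the following properties.

**C1.** For every point $u$, at least $n^{1-1/(3k)}$ of the edges chosen through $u$ have all their other points in $U$.

**C2.** For every good triple $p$, at least $n^{1-1/(3k)}$ of the triples chosen for $p$ lie in $U$.

Add good points at unused sites outside $B$ so that, for some $m=O(qn)$, the set $U$ has $m+1$ points in each of $V_1,V_2,V_3$ and $m$ points in each other class. Take $\mathcal F$ from Theorem 3.5 and then $A$ from Theorem 3.4. The empty sublist shows that $A$ is matchable, so it has equally many points in each class.

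Let $S$ be the set of sites not used by $B$, $U$ or $A$. In the partite case $S$ has equally many points in each class, and in the symmetric case $k$ divides $|S|$. Apply Theorem 3.2 to $S$. At each of the $O(n^{1-1/(2k)})$ uncovered sites of $S$ choose a point, taking equally many from each class. By C1, we can greedily extend the matching to cover these points by edges whose other points lie in $U$.

Let $L$ be the unused part of $U$. Equally many points were taken from each class, so $L=p+t_1+\dots+t_{m'}$, where $m'\le m$, $p$ is a good triple, and each $t_i$ has one point in each class. Applying Lemma 3.6 a total of $m'$ times gives a good triple $p^*$ with
$$\|L-p^*\|\le(2k+7)m.$$
As $|U\setminus L|=O(n^{1-1/(2k)})$, property C2 gives a triple $p'\subseteq L$ with $\|p^*-p'\|\le2k+8$. Hence $\|L\setminus p'\|\le10|U|$, and so $A\cup(L\setminus p')$ is matchable. This completes a matching whose only uncovered sites are those of $B$ and $p'$. ∎

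### 3.4 Derivation of Theorems 1.3–1.5

For Theorem 1.5, add an arbitrary $n$th square. Let $w(x,y,z,\ell)$ be the indicator that square $\ell$ has symbol $z$ in cell $(x,y)$. Now apply the partite case of Theorem 3.1 with $k=4$, discarding the added square.

For Theorem 1.4, suppose first that $n$ is large. If $k=3$, apply Theorem 3.1 to $A$. If $k\ge4$, apply its four-dimensional case to
$$w(x,y,z,\ell)=A(x,y,z,\ell,\dots,\ell),$$
which satisfies A1. Thus one threshold on $n$ works for all $k$.

The remaining orders are covered, for large $k$, by the next proposition. This completes the derivation of Theorems 1.3 and 1.4. The proof is a standard correlation argument of the kind used by Mossel [13].

**Proposition 3.7.** *The conclusion of Theorem 1.4 holds whenever $k>2n\log_2n$.*

*Proof.* Assume $n\ge2$, and put $f=nA$ and $g=f-1$. Then $g$ has mean zero on every line, so it lies in the $k$th tensor power of the space of mean-zero functions on $[n]$. Take independent uniform permutations $\sigma_1,\dots,\sigma_k$ of $[n]$, and let
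$$y_i=(\sigma_1(i),\dots,\sigma_k(i)),\qquad F_m=\prod_{i\le m}f(y_i).$$

Let $m\le n-1$, and let $h$ have mean zero on $[n]$. The conditional expectation of $h(\sigma_1(m))$ given $\sigma_1(1),\dots,\sigma_1(m-1)$ is the average of $h$ over a random set of size $r=n-m+1\ge2$. Its second moment is
$$\frac{n-r}{r(n-1)}\,\mathbb Eh^2\le\frac12\,\mathbb Eh^2.$$
Taking tensor powers, the $L^2$-norm of $\mathbb E(g(y_m)\mid y_1,\dots,y_{m-1})$ is at most $2^{-k/2}n$. Since $0\le F_{m-1}\le n^{m-1}$, it follows that $|\mathbb EF_m-\mathbb EF_{m-1}|\le n^m2^{-k/2}$. Therefore $\mathbb EF_{n-1}\ge1-n^n2^{-k/2}>0$. ∎

### 3.5 Quoted results

Besides Chernoff's bound, we use two results. The *codegree* of two vertices in a hypergraph is the number of edges containing both.

**Theorem 3.8 (Molloy and Reed [10]).** *For each $k$ there is a $c_k$ such that the following holds when $\Delta/C$ is sufficiently large. The edges of a $k$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $C$ can be partitioned into at most*
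$$\bigl(1+c_k(\Delta/C)^{-1/k}\log^4(\Delta/C)\bigr)\Delta$$
*matchings.*

**Lemma 3.9 (Montgomery [11]; see also [12, Lemma 2.1]).** *There is an $h_0$ such that, for every $h\ge h_0$, there is a bipartite graph with maximum degree at most $100$ and the following property. Its classes are $T$ and $Y_1\cup Y_2$, where $|T|=3h$ and $|Y_1|=|Y_2|=2h$. For every $Y'\subseteq Y_2$ of size $h$, it has a perfect matching between $T$ and $Y_1\cup Y'$.*

## 4 Almost-perfect matchings

Deleting sites makes the degrees slightly unequal. We correct this by reweighting the edges, in the spirit of the regularity boosting of [5].

*Proof of Theorem 3.2.* Let $W_i$ be the set of points of $V_i$ with sites in $S$. These sets have the same size, which is $(1-o(1))n$. Let $W$ be their union and $E_0$ the set of simple edges within $W$. A random edge through any $u\in W$ lies in $E_0$ with probability $1-o(1)$.

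For a function $g$ on the edges which vanishes outside $E_0$, define
$$(\partial g)(u)=\mathbb E(g(e)\mid u\in e)\qquad(u\in W).$$
Call $b:W\to\mathbb R$ *balanced* if it has the same mean $\bar b$ on each $W_i$. Every $\partial g$ is balanced, since its sum on each $W_i$ is $n\,\mathbb Eg(e)$. For balanced $b$, put
$$(Rb)(e)=\sum_{u\in e}b(u)-(k-1)\bar b\qquad(e\in E_0),$$
and let $Rb$ vanish elsewhere. Each other coordinate of a random edge through $u$ is uniform, so
$$\max|b-\partial Rb|\le o(1)\max|b|.$$

Starting from $b_0=1$, let $b_{j+1}=b_j-\partial Rb_j$. The series $g=\sum_{j\ge0}Rb_j$ converges. It satisfies $\partial g=1$, and $g=1+o(1)$ on $E_0$.

Form a hypergraph on $S$ by including each $k$-set independently with probability
$$\frac{n^{3-k}}{2\cdot k!}\sum_e g(e)w(e),$$
where the sum is over the edges of $E_0$ with that set of sites. All expected degrees equal the same number $\Delta=\Theta(n)$, and all expected codegrees are $O(1)$. By Chernoff's bound, some outcome has degrees $(1\pm n^{-1/3})\Delta$ and codegrees at most $\log^2n$.

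Theorem 3.8 partitions its edges into $(1+O(n^{-1/(2k)}))\Delta$ matchings. The largest covers $(1-O(n^{-1/(2k)}))|S|$ sites, and each of its members is the set of sites of an edge in $E_0$. ∎

## 5 Switchers

In [12], short colour switchers are joined along paths in an auxiliary graph. We also use an auxiliary graph. Each of its edges is a small configuration containing a frame, and a cycle of otherwise disjoint configurations gives a switcher.

### 5.1 Cycles without conflicts

The next lemma is a weighted form of Janzer's cycle lemma [6], and we follow his proof. We include it because our conflict relation is not symmetric. Janzer's work is also used to construct switching gadgets in [4].

**Lemma 5.1.** *Let $\Gamma$ be a loopless multigraph on $N$ vertices with positive edge weights. Suppose that its weighted degrees are at most $D$ and have average at least $\rho D>0$. Let $\ell\ge\max\{2,\log N\}$ be an integer, and let $\beta\le\rho^2/(200\ell^3)$. For each vertex $s$ and edge $f$, let $F(s,f)$ be a set of edges at $s$ with total weight at most $\beta D$.*

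*Then there is a closed walk $s_0f_1s_1\dots f_{2\ell}s_{2\ell}$ such that, for every $i$ and with indices modulo $2\ell$,*
$$f_i\notin F(s_i,f_j)\quad(i<j\le i+\ell),\qquad f_i\notin F(s_{i-1},f_j)\quad(i-\ell\le j<i).$$

*Proof.* The weight of a walk is the product of its edge weights. Let $h_j(a,b)$ be the total weight of the walks of length $j$ from $a$ to $b$. Then $T_j=\sum_{a,b}h_j(a,b)^2$ is the total weight of the closed walks of length $2j$.

It is also the sum of the $2j$th powers of the eigenvalues of the weighted adjacency matrix. The largest eigenvalue is at least $\rho D$, so Hölder's inequality gives
$$T_{\ell-1}\le N^{1/\ell}T_\ell^{1-1/\ell}\le\frac{3T_\ell}{(\rho D)^2}.$$

Consider the closed walks for which $f_1\in F(s_1,f_j)$ for some $2\le j\le\ell+1$. Write $b=s_{\ell+1}$ and $\theta=24\ell/(\rho^2D)$.

Suppose first that $h_{\ell-1}(s_0,b)\le\theta h_\ell(s_1,b)$. Choose the walk from $s_1$ to $b$, then $f_1$, and then the rest. The choices for $f_1$ have total weight at most $\ell\beta D$, so these closed walks have total weight at most $\ell\beta D\theta T_\ell$.

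For the other closed walks, choose the walk from $b$ to $s_0$, then $f_1$, and then the rest. Their total weight is at most $DT_{\ell-1}/\theta$.

These two bounds sum to less than $T_\ell/(4\ell)$. By rotation and reflection, the same holds for each of the $4\ell$ conditions in the statement. Some closed walk therefore satisfies them all. ∎

### 5.2 Moves

Call an element of $V_3\times\dots\times V_k$ a *colour*, and regard an edge $(x,y,c)$ as joining $x\in V_1$ to $y\in V_2$ in colour $c$. By A1, each matrix $w(\cdot,\cdot,c)$ is doubly stochastic. A *step in colour $c$* passes from one of $V_1,V_2$ to the other with these transition probabilities.

A step in any fixed colour preserves the uniform distribution. By $(\ast)$, a step from a fixed point in a uniformly random colour ends at a uniform point.

We construct a *random move* as follows.

1. Take a random frame, with centre $e$ and rim $X$. The rim has $k-1$ points in each class. By a fixed rule, arrange them into $k-1$ pairs in $V_1\times V_2$ and $k-1$ colours.

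2. For each of these pairs $(x,y)$, choose uniform points $x'\in V_1$ and $y'\in V_2$. Extend $(x,y')$, $(x',y')$ and $(x',y)$ to random edges, conditioned on these first two coordinates. Make all choices independently. This gives a path with two *outer* edges and one *middle* edge.

3. Put $h=2(k-1)$. Let $a_1,\dots,a_h$ be the colours from the rim and the middle edges, and let $b_1,\dots,b_h$ be the colours of the outer edges. Choose independent uniform colours $g_0,\dots,g_h$.

4. From independent uniform points $p,q\in V_1$, run walks $Q,Q'$ with respective colour sequences
$$g_0,a_1,g_1,\dots,a_h,g_h\qquad\text{and}\qquad g_0,b_1,g_1,\dots,b_h,g_h.$$
The walks are independent given the colours. Let their ends be $p',q'\in V_2$.

The points of the move are those of the frame, the inner points and colours of the paths, the colours $g_i$, and the points visited by the walks. There are $O(1)$ of them. The two *states* of the move are
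$$s=(q,p)\in V_1^2\qquad\text{and}\qquad s'=(p',q')\in V_2^2.$$

**Lemma 5.2.** *A random move has the following properties.*

(i) *Given the frame, each other point is uniform in its class.*

(ii) *Each state is uniform. Given either state, each other point is uniform in its class.*

(iii) *The move is simple with probability $1-O(1/n)$.*

*Proof.* Given the frame, the outer edges of a path are independent random edges through $x$ and $y$, and the middle edge is a random edge. Given everything in steps 1–3, each point of either walk is uniform. This proves (i).

The state $s$ is uniform and independent of steps 1–3. Given $s$, steps 1–2 and $g_1,\dots,g_h$, the first step of either walk ends at a uniform point. The later steps preserve uniformity, which proves (ii) for $s$. Given the colours, the reversed walks also have independent uniform starting points and take steps in the prescribed colours. The same argument, using $g_h$, therefore applies to $s'$.

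For (iii), it suffices to show that the points, which are all uniform, are pairwise independent.

Within the frame, this follows from $(\ast)$. Property (i) handles pairs with just one point in the frame. For points on the paths, use the description above and the fact that, given an outer edge, the middle edge is a random edge through their common point. The coordinates of the $g_i$ are independent of each other and of all earlier choices. Each point of a walk is uniform given steps 1–3 and the other walk.

It remains to consider two points on the same walk. If a step in some colour $g_i$ lies between them, condition on the walk before this step and on all the other colours. The later point is then uniform.

Otherwise, the two points are joined by one step in a colour $a_i$ or $b_i$. This colour is uniform. Indeed, it is either the colour of a random edge, or is made of rim points in $V_3,\dots,V_k$, and these are independent and uniform by $(\ast)$. The step is therefore a random edge, so its ends are independent. ∎

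For a simple move, define two matchings.

- $M^+$ consists of the outer edges, the $a_i$-edges of $Q$, and the $g_i$-edges of $Q'$.
- $M^-$ consists of the middle edges, the $g_i$-edges of $Q$, and the $b_i$-edges of $Q'$.

The matching $M^+$ covers the whole move except for $e\cup\{p,p'\}$. The matching $M^-$ covers it except for $e\cup X\cup\{q,q'\}$. Adding $e$ to $M^+$, or the other $k$ edges of the frame to $M^-$, gives the following.

**D.** If $r,r'$ are the states of a simple move, in either order, then deleting the second point of $r$ and the first point of $r'$ leaves a matchable set.

### 5.3 Proof of Theorem 3.3

We first show that a random frame is robust with probability $1-o(1)$. For each simple frame which is not robust, fix a set $W$ of at most $n/\log^4n$ sites which meets every switcher for its rim. For a move $f$ with this frame, write $W(f)$ for this set.

Define a multigraph $\Gamma$ on $V_1^2\cup V_2^2$. Its edges are the simple moves $f$ whose frame is not robust and whose points outside the frame avoid $W(f)$. Each joins its two states and is weighted by its probability. Let $\rho$ be the total weight. By Lemma 5.2(i) and (iii), a random frame fails to be robust with probability at most $\rho+o(1)$.

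Suppose that $\rho\ge\log^{-1/3}n$. The degrees of $\Gamma$ are at most $D=n^{-2}$, and their average is $\rho D$. Let $F(s,f)$ consist of the moves at $s$ having a point outside $s$ whose site belongs to $f$ or to $W(f)$. By Lemma 5.2(ii), this set has weight $O(D/\log^4n)$. We may thus apply Lemma 5.1 with $\ell=\lceil\log(2n^2)\rceil$.

In the resulting closed walk, the points of $f_i$ outside its two states avoid the sites of $f_j$ and $W(f_j)$ for all $j\ne i$. Applying the conditions at $i$ and at $i+1$ shows that $s_i$ avoids them for all $j\notin\{i,i+1\}$. Hence the moves share sites only in the states which join consecutive moves.

Rotate the indices so that $s_0\in V_1^2$. Let $X$ be the rim of $f_1$, and let $Z$ contain all the points of the moves except for the frame of $f_1$. Then $|Z|=O(\log n)$, and $Z$ avoids $W(f_1)$.

Take $M^+$ in $f_1$. In every other $f_i$, use D to cover everything except the second point of $s_{i-1}$ and the first point of $s_i$. Each point of each state is then covered exactly once, so $Z\cup X$ is matchable. Taking $M^-$ in $f_1$ and using D in the opposite order shows that $Z$ is matchable. This contradicts the choice of $W(f_1)$.

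Thus a random frame fails to be robust with probability at most $\varepsilon^4$, for some $\varepsilon=o(1)$. Call an edge *weak* if the conditional failure probability with that centre exceeds $\varepsilon^2$. A random edge is weak with probability at most $\varepsilon^2$.

Call a point good if a random edge through it is weak with probability at most $\varepsilon$. At most $\varepsilon n$ points in each class are not good. Finally, call an edge good if it is not weak and all its points are good. By $(\ast)$, properties B1–B3 hold with $\delta=2k\varepsilon$. ∎

## 6 Absorption structure

We prove Theorem 3.4 by building an abstract hypergraph with the required flexibility and then replacing its edges by switchers. Its vertices are called *nodes*, and each is labelled by a good point. Its edges are called *virtual edges*, and the labels on each form a good edge.

### 6.1 The abstract structure

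For each entry of $\mathcal F$, create a virtual edge on $k$ new nodes, labelled by the points of that entry. For each $u\in U$, create one more node $\nu_u$, labelled $u$.

The nodes labelled $u$ so far form the *pool* of $u$. Let $N_u$ be its size, let $r_u$ be the number of positive entries of $\mathcal F$ containing $u$, and put $a_u=N_u-r_u$.

For each non-empty pool, take the graph from Lemma 3.9 with $h=\max\{N_u,h_0\}$, and identify the pool with a subset of $Y_2$. Create new nodes labelled $u$ for all the vertices of $Y_1$ and for $h-a_u$ further vertices of $Y_2$. Delete the rest of $Y_2$.

Fix a good edge through $u$, and replace each vertex of $T$ by $k-1$ new nodes labelled by its other points. Each remaining edge of the graph now gives a virtual edge. By Lemma 3.9, disjoint virtual edges of this kind can cover exactly the new nodes together with any prescribed $a_u$ nodes of the pool.

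There are $O(|U|+|\mathcal F|)$ nodes in total, and each lies in at most $101$ virtual edges.

Suppose that a sublist $\mathcal J$ has sum $L\subseteq U$. Select the virtual edges of the positive entries outside $\mathcal J$ and of the negative entries in $\mathcal J$. In the pool of $u$, these cover $r_u-1$ nodes if $u\in L$, and $r_u$ nodes otherwise. After setting aside $\nu_u$ for each $u\in L$, exactly $a_u$ nodes of the pool remain. Therefore the following holds.

**E.** If $L\subseteq U$ is the sum of a sublist of $\mathcal F$, then disjoint virtual edges cover exactly the nodes other than $\nu_u$, $u\in L$.

In particular, taking $L=\emptyset$, every node lies in some virtual edge.

### 6.2 Embedding the structure

For each node $\nu$ in turn, we choose an edge through its label. Let $X_\nu$ be the set of its other $k-1$ points. Once all these choices are made, each virtual edge determines a frame, whose centre is given by its labels.

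For each virtual edge, track the probability that its frame is not robust if all the remaining choices are independent random edges through the labels. By B3, this is initially at most $\delta$.

Consider a random choice for the next node. By Markov's inequality, with probability at least $1-101/1000$, none of the tracked probabilities grows by a factor greater than $1000$. With probability $1-o(1)$, the set $X_\nu$ avoids $B$, the sites of $U$, and the sites of all earlier sets $X_{\nu'}$. Make a choice with both properties.

At the end, each tracked probability is at most $1000^k\delta<1$, and so is zero. All the frames are therefore robust.

Now choose a switcher for each of their rims in turn. Require it to avoid $B$ and the sites of $U$, of all the sets $X_\nu$, and of all earlier switchers. This is possible because only $O(n/\log^5n)$ sites are forbidden. Let $A$ be the union of the sets $X_\nu$ and the switchers.

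Given $L$, take the virtual edges from E. For each of these, cover its switcher together with its rim. Cover every other switcher on its own. Finally, use the edge $\{u\}\cup X_{\nu_u}$ for each $u\in L$. This matching covers exactly $A\cup L$, which proves Theorem 3.4. ∎

## 7 Addition structure

### 7.1 A small set of generators

**Lemma 7.1.** *There is a set $K$ of $O(\log n)$ points such that, for every good point $u$, there is a vector $\phi(u)\in\mathbb Z^K$ with $\|u-\phi(u)\|=O(\log n)$.*

*Proof.* Given $K$, call $\min_{y\in\mathbb Z^K}\|u-y\|$ the *cost* of $u$. Enlarging $K$ does not increase any cost. The cost of a point in a good edge is at most one more than the sum of the costs of the other points.

Let $\varepsilon=1/(6k)$. We grow sets of good points $S_1\subseteq V_1$ and $S_2\subseteq V_2$. Initially $K=S_1$ consists of one good point, and $S_2$ is empty.

Suppose that the smaller set, say $S_2$, has fewer than $(1-\varepsilon)n$ points. With probability at least $\varepsilon/2$, a random edge through any $x\in S_1$ is good and has its second point outside $S_2$. By averaging, there is a colour in which such edges from $S_1$ have total weight at least $\varepsilon|S_1|/2$.

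Each point of $V_2$ has total weight $1$ in this colour, so these edges reach at least $\varepsilon|S_1|/2$ points outside $S_2$. Add those points to $S_2$, and add the points of the colour to $K$. This multiplies $|S_1|+|S_2|$ by at least $1+\varepsilon/4$, and raises the largest cost in $S_1\cup S_2$ by at most $1$. After $O(\log n)$ rounds, both sets have at least $(1-\varepsilon)n$ points.

Now let $j\ge3$. With probability at least $1-3\varepsilon$, a random edge is good and has its first two points in $S_1\cup S_2$. Fix its coordinates outside $\{1,2,j\}$ so that this bound still holds conditionally, and add the fixed points to $K$. The $j$th coordinate is still uniform. Hence at least $(1-3\varepsilon)n$ points of $V_j$ have cost $O(\log n)$.

Finally, as $\delta+3\varepsilon k<1$, every good point lies in a good edge whose other points all have cost $O(\log n)$. ∎

### 7.2 Proof of Theorem 3.5

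Extend $\phi$ linearly, and let
$$\mathcal X=\{\phi(L):L\subseteq U,\ \|L\|\le10|U|\}.$$
Every $x\in\mathcal X$ satisfies $\|x\|=O(|U|\log n)$. In particular, its coordinates have absolute value at most $n^2$.

Take a maximal *dissociated* subset $\mathcal D\subseteq\mathcal X$, that is, a maximal subset whose subset sums are all distinct. Counting the possible sums gives
$$2^{|\mathcal D|}\le(2n^2|\mathcal D|+1)^{|K|},$$
so $|\mathcal D|=O(\log^2n)$. By maximality, every $x\in\mathcal X$ is a combination of the members of $\mathcal D$ with coefficients in $\{-1,0,1\}$.

Form $\mathcal F$ by concatenating shortest expressions for the vectors $u-\phi(u)$ with $u\in U$, and for both $x$ and $-x$ with $x\in\mathcal D$. Its length is $O(|U|\log^3n)$. If $L\subseteq U$ and $\|L\|\le10|U|$, then
$$L=\sum_{u\in L}(u-\phi(u))+\phi(L)$$
is the sum of a sublist. ∎

### 7.3 Proof of Lemma 3.6

We construct a random triple using at most $2k+7$ edges, each of which is good with probability at least $1-\delta$. Write $p=(p_1,p_2,p_3)$ and $t=(t_1,\dots,t_k)$.

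*Randomising two points.* Take independent random edges $f_1=(p_1,b,c)$ through $p_1$ and $f_2=(a,p_2,c')$ through $p_2$, where $c,c'$ are colours. Each of the pairs $(b,c')$ and $(a,c)$ is uniform. Completing them according to $w$ therefore gives random edges $f_3=(x_1,b,c')$ and $f_4=(a,x_2,c)$. Each of $x_1,x_2$ is uniform, and
$$p_1+p_2-x_1-x_2=f_1+f_2-f_3-f_4.$$

*Exchanging one point for another.* Let $u,u'\in V_j$. Put $i=2$ if $j=1$, and $i=1$ otherwise. Choose a random edge $f$ conditioned to contain $u$ and $x_i$. Since $x_i$ is uniform, $f$ is distributed as a random edge through $u$.

Form $f'$ from $f$ by replacing $u$ with $u'$ and choosing a new $i$th coordinate $x_i'$ according to $w$. By $(\ast)$, $f'$ is a random edge through $u'$. Thus $x_i'$ is uniform, and
$$x_i+u-x_i'-u'=f-f'.$$
Replace $x_i$ by $x_i'$.

*Adding $t$.* Fix a good edge $(v_1,\dots,v_k)$, and exchange $t_j$ for $v_j$ for each $j$ in turn. Finally, exchange $p_3$ for an independent uniform point $x_3\in V_3$. Let $p'=(x_1,x_2,x_3)$ be the result.

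Summing the displayed identities, and including the fixed edge, expresses $p+t-p'$ as a signed sum of $2k+7$ edges. In the last exchange, $f'$ is an unconditioned random edge. By B2, all the edges used are good with probability $1-o(1)$. In that event $p'$ is a good triple and $\|p+t-p'\|\le2k+7$.

Given everything before the last exchange, each of the final points $x_1,x_3$ is uniform, because lines in direction $3$ have sum $1$. Each is therefore independent of $x_2$. They are also independent of each other, as they lie in a common random edge. So $p'$ is simple with probability $1-O(1/n)$.

Suppose that fewer than $n/40$ suitable triples have been chosen. The probability that $p'$ shares a site with one of them is at most $9/40$, so we can choose another. ∎

## 8 Derivation of Theorem 1.6 from the technical theorem

We use the symmetric case of Theorem 3.1, so we must turn the design into a function satisfying A1. Put $j=k-3$, and consider $\ell\in[n]^j$. If $\ell$ has a repeated entry, let $w(x,y,z,\ell)=1/n$ for all $x,y,z$.

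Otherwise, regard $\ell$ as a set and put $\alpha=1-j/(n-j)$. Define $w(x,y,z,\ell)$ to be

- $\alpha\mu/\lambda$, if $x,y,z$ are distinct points outside $\ell$ and the block $\{x,y,z\}\cup\ell$ has multiplicity $\mu$;
- $\alpha$, if $x=y=z\notin\ell$;
- $1/(n-j)$, if exactly one of $x,y,z$ lies in $\ell$;
- $1/j$, if all three lie in $\ell$; and
- $0$, in every other case.

Fix two of $x,y,z$. The sum over the third is $\alpha+j/(n-j)$ if neither lies in $\ell$, is $(n-j)/(n-j)$ if exactly one does, and is $j/j$ if both do. Thus A1 holds. Moreover, the sites of every simple edge form a block.

For A2, fix a point $u$ and a direction $h\in\{1,2,3\}$ other than that of $u$. By $(\ast)$, in a random edge through $u$, the $k-1$ coordinates other than the $h$th have distinct sites with probability $1-O(1/n)$. Given this, the $h$th completes a block with probability $\alpha=1-O(1/n)$.

Theorem 3.1 now gives disjoint blocks missing exactly $|B|+3\le k+2$ points. ∎

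## 9 Final remarks

**Full transversals.** We have not proved Conjecture 1.1. Our argument never identifies the group hidden in the array, and so it cannot decide whether the remainder can itself be made an edge. Any proof of the conjecture must use more than A1. For example, take $w(x,y,z,\ell)$ to be the indicator that $x+y+z\equiv c_\ell\pmod n$. For every $n\ge2$, the constants $c_\ell$ can be chosen to rule out a perfect matching.

**The constant for designs.** Theorem 1.6 gives the largest conceivable matching, with $\lfloor n/k\rfloor$ blocks, unless $n\equiv0,1,2\pmod k$. In those cases it gives one block fewer. For $k\ge4$, we do not know when this loss is necessary.

**Designs of smaller strength.** Condition A1 lets us complete any $k-1$ suitable points to an edge, and this is unavailable in a Steiner system $S(t,k,n)$ with $t\le k-2$. When $2t>k$, completing $t$ points to a block still replaces them by fewer points. It would be interesting to know whether this is enough to give a matching with a bounded remainder.

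## References

[1] N. Alon, J.-H. Kim and J. Spencer. Nearly perfect matchings in regular simple hypergraphs. *Israel J. Math.* 100, 1997.

[2] J. Barát, A. Gyárfás and G. N. Sárközy. Rainbow matchings in bipartite multigraphs. *Period. Math. Hungar.* 74, 2017.

[3] C. Bowtell and P. Keevash. The $n$-queens problem. arXiv:2109.08083.

[4] C. Bowtell, R. Montgomery, A. Müyesser and A. Pokrovskiy. A proof of Andersen's rainbow path conjecture for large $n$. arXiv:2608.06369.

[5] S. Glock, D. Kühn, A. Lo and D. Osthus. The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$. *Mem. Amer. Math. Soc.* 284, 2023.

[6] O. Janzer. Rainbow Turán number of even cycles, repeated patterns and blow-ups of cycles. *Israel J. Math.* 253, 2023.

[7] P. Keevash and R. Mycroft. A geometric theory for hypergraph matching. *Mem. Amer. Math. Soc.* 233, 2015.

[8] P. Keevash, A. Pokrovskiy, B. Sudakov and L. Yepremyan. New bounds for Ryser's conjecture and related problems. *Trans. Amer. Math. Soc. Ser. B* 9, 2022.

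[9] A. V. Kostochka and V. Rödl. Partial Steiner systems and matchings in hypergraphs. *Random Structures Algorithms* 13, 1998.

[10] M. Molloy and B. Reed. Near-optimal list colorings. *Random Structures Algorithms* 17, 2000.

[11] R. Montgomery. Spanning trees in random graphs. *Adv. Math.* 356, 2019.

[12] R. Montgomery. A proof of the Ryser-Brualdi-Stein conjecture for large even $n$. arXiv:2310.19779.

[13] E. Mossel. Gaussian bounds for noise correlation of functions. *Geom. Funct. Anal.* 19, 2010.

[14] D. Munhá Correia, A. Pokrovskiy and B. Sudakov. Short proofs of rainbow matching results. arXiv:2108.07734.

[15] A. Müyesser and A. Pokrovskiy. A random Hall-Paige conjecture. arXiv:2204.09666.

[16] A. L. Perezhogin, V. N. Potapov and S. Yu. Vladimirov. Every latin hypercube of order 5 has transversals. arXiv:2311.14997.

[17] Z.-W. Sun. An additive theorem and restricted sumsets. *Math. Res. Lett.* 15, 2008.

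[18] A. A. Taranenko. Permanents of multidimensional matrices: properties and applications. *J. Appl. Ind. Math.* 10, 2016.

[19] A. A. Taranenko. Transversals in completely reducible multiary quasigroups and in multiary quasigroups of order 4. *Discrete Math.* 341, 2018.

[20] A. A. Taranenko. Transversals, near transversals, and diagonals in iterated groups and quasigroups. *Electron. J. Combin.* 28, 2021.

[21] V. H. Vu. New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help. *Random Structures Algorithms* 17, 2000.

[22] I. M. Wanless. Transversals in Latin squares: a survey. In *Surveys in Combinatorics 2011*, Cambridge University Press, 2011.

[23] D. E. Woolbright. An $n\times n$ Latin square has a transversal with at least $n-\sqrt n$ distinct symbols. *J. Combin. Theory Ser. A* 24, 1978.
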